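\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\lev}{lev}

\begin{document}

\title[A dimension gap for critical circle coverings]{Tongues of multicritical circle coverings and a dimension gap in the regular or stochastic dichotomy}
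\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider families $f_a=F+a$ of circle coverings with negative Schwarzian derivative and any finite number of non-flat critical points. The basic example is the critical line of the Double Standard Map family,
\[
f_{a,1}(x)=2x+a+\frac1\pi\sin(2\pi x)\mod 1.
\]
We prove that, outside a set of parameters of Hausdorff dimension strictly less than one, every critical point either tends to an attracting cycle or satisfies the Collet--Eckmann condition. For these parameters the chaotic set is either the whole circle or has Hausdorff dimension less than one.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{Double Standard Maps} of Misiurewicz and Rodrigues \cite{MR} are the degree two circle maps
\[
f_{a,b}(x)=2x+a+\frac b\pi\sin(2\pi x)\mod 1,\qquad a\in\R/\Z,\quad 0\le b\le1 .
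\]
The parameters with an attracting cycle are arranged in \emph{tongues}, which are connected by a theorem of Dezotti \cite{D}. Banerjee, Bhattacharyya and Mukherjee \cite{BBM} uniformized the tongues. They also identified the maximal chaotic set of $f_{a,b}$ in two situations. In the interior of a tongue it is a hyperbolic Cantor set, whose dimension is a real-analytic function of the parameter. Off the closure of the union of the tongues it is the whole circle.

What happens at the remaining parameters? For $b<1$, a map without attracting or neutral cycles is expanding, by Ma\~n\'e's theorem. The difficulty lies on the line $b=1$, where the maps have a cubic critical point. The tongues are dense in this line \cite{LS}, but they do not fill it. Indeed, for a set of parameters of positive length the critical point $c$ of $f=f_{a,1}$ satisfies the \emph{Collet--Eckmann condition}
\[
\liminf_{n\to\infty}\frac1n\log (f^{n})'(f(c))>0
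\]
(see \cite{BMR}). Palis' conjectures \cite{Pa} predict that these two kinds of behavior, \emph{regular} and \emph{stochastic}, account for almost all parameters. We prove a stronger statement, and we prove it for coverings with any number of critical points.

\subsection*{A dimension gap for the exceptional parameters}
By a \emph{critical circle covering} we mean an increasing $C^1$ map $F:\R\to\R$ with the following properties.
\begin{itemize}[leftmargin=8mm]
\item $F(x+1)=F(x)+D$ for an integer $D\ge2$.
\item The set $\Crit$ of critical points is non-empty and finite modulo $1$. Near $c\in\Crit$ we have $|F(x)-F(c)|=|\psi_c(x)|^{\ell_c}$, where $\psi_c$ is a $C^3$ diffeomorphism and the \emph{order} $\ell_c>1$ is a real number.
\item Off $\Crit$, the map $F$ is $C^3$ and has negative Schwarzian derivative.
\end{itemize}
We study the circle maps induced by $f_a=F+a$, $a\in\R$. The positions and orders of the critical points are arbitrary, as one sees by taking $F'$ proportional to $\prod_i|\sin\pi(x-c_i)|^{\ell_i-1}$. The choice $F'(x)=4\cos^2(\pi x)$ gives $f_{a,1}$.

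\begin{thmx}\label{main_intro}
For every critical circle covering $F$ there is a set $E\subset\R$ with $\dim_H E<1$ such that the following holds for $a\notin E$. All cycles of $f_a$ are hyperbolic, and every critical point of $f_a$ either tends to an attracting cycle or satisfies the Collet--Eckmann condition.
\end{thmx}
\noindent(See Theorem~\ref{growth_thm}.)

\begin{cor}\label{dsm_cor}
The set of $a$ for which $f_{a,1}$ has no attracting cycle and fails the Collet--Eckmann condition has Hausdorff dimension less than one.
\end{cor}

The models for Theorem~\ref{main_intro} come from two directions. For critical circle \emph{homeomorphisms}, \'Swi\k{a}tek \cite{Sw} showed that the tongues have full measure, and Graczyk and \'Swi\k{a}tek \cite{GrS} showed that their complement has dimension less than one. There are no stochastic parameters in that setting. For the real quadratic family, Lyubich \cite{Ly} proved that almost every map is regular or stochastic, and Avila and Moreira \cite{AM} proved that almost every non-regular map is Collet--Eckmann. They have also announced a dimension gap for that family. Other unimodal families are treated in \cite{ALM,ALS,Cl}.

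These unimodal results rest on complex parapuzzles, a technique tied to a single critical point. For several critical points, the closest results that we know are the local theorems of Tsujii \cite{Ts} and of Gao and Shen \cite{GaS}. They start from a map whose critical orbits are already known to expand. Theorem~\ref{main_intro} makes no such assumption, and its proof uses only real methods.

\subsection*{The size of the chaotic set}
Let $\cC_a$ be the \emph{chaotic set} of $f_a$, that is, the complement of the basins of its attracting cycles. For a Double Standard Map in a tongue this is the hyperbolic set studied in \cite{BBM}. When there are several critical points, an attracting cycle may coexist with recurrent critical points in $\cC_a$.

\begin{thmx}\label{chaotic_intro}
For $a\notin E$, one of the following holds.
\begin{enumerate}[\upshape(1),leftmargin=8mm]
\item $f_a$ is topologically conjugate to $x\mapsto Dx$, the set $\cC_a$ is the whole circle, and all critical points satisfy the Collet--Eckmann condition.
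\item $f_a$ has an attracting cycle, and $\dim_H\cC_a<1$.
\end{enumerate}
For Lebesgue almost every $a$ of the second kind, all critical points tend to attracting cycles and $\cC_a$ is a hyperbolic set.
\end{thmx}
\noindent(See Section~\ref{size_subsec}.)
\smallskip

Suppose that $F$ is $C^3$ and that its critical points have a common order, as is the case for $f_{a,1}$. Then the maps of the first kind have an absolutely continuous invariant probability measure with exponential decay of correlations, by \cite[Theorems~1 and~2]{BLS}.

The main new ingredient is Proposition~\ref{bad_prop}. Call a scale $m$ \emph{bad} if an interval of that size can be pulled back over the same critical point twice without becoming much shorter than $m$. The proposition charges every small bad scale to a tongue near $a$. If one tongue is charged for many scales, as happens near a saddle-node, then $a$ is exponentially close to it. Hence a parameter with many bad scales is a point of mean porosity of the complement of the tongues. At a scale which is not bad, one can pull back through each critical point at most once. In Section~\ref{expansion_sec} this takes the place of the expansion assumed at the start of a parameter exclusion argument.

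The monotonicity of $f_a(x)$ in both variables is essential to the proof. We obtain nothing for maps with turning points, such as $f_{a,b}$ with $b>1$, and we do not determine the value of $\dim_HE$.

\section{Background on critical circle coverings}\label{background_sec}

We work on the real line, where $f=f_a$ is a homeomorphism. Cycles and basins refer to the induced circle map, and $\cC_a$ is regarded as a closed $\Z$-periodic subset of $\R$ with $f(\cC_a)=\cC_a$. A \emph{critical class} is a set $c+\Z$ with $c\in\Crit$. Let $\nu$ be the number of critical classes, and let $\ell_0$ and $\ell$ be the least and the greatest order.

We write $[x,y]$ for the interval between $x$ and $y$ in either order, and $A\cdot J$ for the interval concentric with $J$ of length $A|J|$. A \emph{translate} is always a translate by an integer. We say that $U$ is \emph{$\tau$-well inside} $T\supset U$ if both components of $T\setminus U$ have length at least $\tau|U|$. The letter $C$ and the symbols $\lesssim$, $\asymp$ refer to constants that depend only on $F$ and on the quantities named in the statement at hand. They never depend on $a$.

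\subsection{Basic properties}
Non-flatness gives, for intervals $J\subset T$ with $|T|\le6$,
\begin{equation}\label{nonflat_eqn}
\begin{gathered}
\max_TF'\lesssim\frac{|F(T)|}{|T|},\qquad
\frac{|F(J)|}{|F(T)|}\gtrsim\Big(\frac{|J|}{|T|}\Big)^{\ell},\\
\frac{|F(J)|}{|F(T)|}\lesssim\Big(\frac{|J|}{|T|}\Big)^{\ell_0}\quad\text{if }J\cap\Crit\ne\emptyset .
\end{gathered}
\end{equation}
It also shows that the Schwarzian derivative $SF$ tends to $-\infty$ at $\Crit$, so $\sup SF<0$.

If an open interval $W$ contains no critical value of $f^n$, then negativity of the Schwarzian derivative means that
\begin{equation}\label{concave_eqn}
\big((f^n)'\circ f^{-n}\big)^{1/2}\ \text{ is positive and concave on }W.
\end{equation}
Hence, if $U$ is $\tau$-well inside $W$, the logarithm of this function is $C(\tau)/|U|$-Lipschitz on the $\tau|U|/2$-neighborhood of $U$. We refer to this as the \emph{Koebe principle} (cf.\ \cite[Chapter~IV]{MS}).

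We call $a$ \emph{admissible} if $f_a$ has no neutral cycle and $f_a^n(\Crit)\cap\Crit=\emptyset$ for all $n\ge1$.

\begin{lem}\label{basic_lem}
\begin{enumerate}[\upshape(1),leftmargin=8mm]
\item The limit $\phi_a(x)=\lim D^{-n}f_a^n(x)$ is continuous in $(a,x)$ and non-decreasing in each variable. It satisfies $\phi_a\circ f_a=D\phi_a$, $\phi_a(x+1)=\phi_a(x)+1$ and $\phi_{a+1}=\phi_a+1/(D-1)$.
\item Let $q\ge1$, $p\in\Z$, $g=f_a^q-p$ and $\theta=p/(D^q-1)$. Then
\begin{equation}\label{linear_eqn}
\phi_a\circ g-\theta=D^q(\phi_a-\theta).
\end{equation}
We have $\phi_a(x)=\theta$ if and only if the forward $g$-orbit of $x$ is bounded, and then this orbit converges to a fixed point of $g$.
\item All but countably many parameters are admissible.
\item Let $a$ be admissible and $\delta>0$. There are $\lambda>1$ and $\eta>0$ such that $(f^n)'(x)\ge\eta\lambda^n$ whenever $x\in\cC_a$ and $\dist(f^j(x),\Crit)\ge\delta$ for $0\le j<n$.
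\end{enumerate}
\end{lem}
\begin{proof}
The function $f_a(x)-Dx$ is periodic in $x$, so the limit in (1) is locally uniform. The listed properties follow, and so does (2), because orbits of $g$ are monotone. Item (4) is the theorem of Misiurewicz and Ma\~n\'e \cite[Chapter~III, \S\S3,\,5]{MS}.

For (3), note that $\partial_af_a^n\ge1$. Thus each critical relation holds for at most one $a$. Let $x_0$ be a neutral fixed point of $g=f_{a_0}^q-p$. The solutions of $f_a^q(x)-p=x$ near $(a_0,x_0)$ form a $C^3$ curve $a=\alpha(x)$, and the neutral ones are the zeros of $\alpha'$. Since $Sg<0$, the function $g(x)-x$ vanishes to order $2$ or $3$ at $x_0$, and so does $\alpha(x)-a_0$. Hence $x_0$ is an isolated zero of $\alpha'$.
\end{proof}

We usually write $\phi$ for $\phi_a$. The forward orbit of a critical point outside $\cC_a$ stays at a positive distance from $\cC_a$. Therefore:
\begin{equation}\label{near_eqn}
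\text{if $c\in\Crit$ and $\dist(f^n(c),\cC_a)<m_0(a)$ for some $n\ge0$, then $c\in\cC_a$,}
\end{equation}
where $m_0(a)>0$ depends only on $a$.

\subsection{Controlled chains}
A \emph{chain} is a sequence of compact intervals $U_j=f^j(U_0)$, $0\le j\le n$. Its \emph{order} is the number of $j<n$ for which the interior of $U_j$ meets $\Crit$. If $|U_n|\le1$ (or $\le6$), then the same bound holds for all $U_j$.

\begin{defn}
A chain $(U_j)_{j=0}^n$ is \emph{$(b,\tau)$-controlled} if there is a chain $(T_j)_{j=0}^n$ of order at most $b$ such that $|T_n|\le6$ and $U_n$ is $\tau$-well inside $T_n$.
\end{defn}

The indices $0,\dots,n$ then split into at most $b+1$ \emph{blocks} $\{i,\dots,e\}$ such that $f^{e-i}$ is a diffeomorphism on the interior of $T_i$.

\begin{lem}\label{chain_lem}
Let $(U_j)$ be $(b,\tau)$-controlled, let $(J_j)$ be a chain with $J_0\subset U_0$, and let $0\le i\le j\le n$.
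\begin{enumerate}[\upshape(1),leftmargin=8mm]
\item $U_j$ is $C^{-1}$-well inside $T_j$, and $(f^{j-i})'\lesssim|U_j|/|U_i|$ on $U_i$.
\item $\big(|J_i|/|U_i|\big)^C\lesssim|J_j|/|U_j|\lesssim|J_i|/|U_i|$.
\item If $J_0$ meets $\Crit$ and $j\ge1$, then $|J_j|/|U_j|\lesssim\big(|J_0|/|U_0|\big)^{\ell_0}$.
\item $\sum_j|U_j|^2\lesssim1$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1)--(3), go backwards from time $n$. Use the Koebe principle within each block, and \eqref{nonflat_eqn} for the at most $b$ steps between blocks.

For (4), let $\{i,\dots,e\}$ be a block and $u=((f^{e-i})')^{-1/2}$. By the chain rule for the Schwarzian derivative and bounded distortion,
\[
\frac{u''}{u}=-\frac12S(f^{e-i})\gtrsim|U_i|^{-2}\sum_{i\le k<e}|U_k|^2\quad\text{on }U_i.
\]
Since $u$ varies by a bounded factor on $U_i$, the sum is bounded.
\end{proof}

\begin{remark}\label{chain_rem}
We will use three consequences, often without comment.

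1) Segments of a controlled chain, and chains contained in it, are controlled.

2) Let $(U_j^+)$ be the chain ending in the $\tau|U_n|/2$-neighborhood of $U_n$. It is controlled, $|U_j^+|\asymp|U_j|$, and $U_j$ is $C^{-1}$-well inside $U_j^+$.

3) If $(T_j)$ has order at most $b$, $|T_n|\le6$, and $T_n=A\cdot J_n$ with $A\ge4$, then $T_j\supset(A^{1/C}/C)\cdot J_j$ for all $j$, where $C=C(F,b)$. To see this, let $U_n=(A/2)\cdot J_n$, and apply Lemma~\ref{chain_lem}(2) to $J_n$ and to the components of $U_n\setminus J_n$.
\end{remark}

\subsection{Mean porosity}
The dimension estimates come from the next lemma. Its first part is a form of the mean porosity theorem of Koskela and Rohde \cite{KR}.

\begin{lem}\label{porosity_lem}
\begin{enumerate}[\upshape(1),leftmargin=8mm]
\item Let $\cG$ be a family of intervals, $P$ a positive integer, and $\epsilon>0$. Call an integer $l\ge0$ \emph{porous} for $x$ if some $G\in\cG$ has $|G|\ge2^{-l}$ and $\dist(x,G)\le P2^{-l}$. The points $x\notin\bigcup\cG$ whose porous integers have upper density at least $\epsilon$ form a set of Hausdorff dimension less than one.
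\item Let $M\ge8$ be a power of $2$. Suppose that a point $\xi(\omega)$ is assigned to some of the dyadic intervals $\omega$. Call $l$ \emph{central} for $x$ if $|x-\xi(\omega)|\le2^{-l}/M$, where $\omega\ni x$ is the dyadic interval of length $2^{-l}$. The points whose central integers have upper density at least $4/M$ form a set of Hausdorff dimension less than one.
\end{enumerate}
\end{lem}
\begin{proof}
Let $B=2^L$. The dyadic intervals with generation in a fixed residue class modulo $L$ form trees in which every interval has $B$ children. Give the children of each interval non-negative weights of mean $1$. Below each root there are at most $B^ne^{-\eta n}$ intervals of depth $n$ along which the product of the weights exceeds $e^{\eta n}$. Hence the points for which this happens for infinitely many $n$ form a set of dimension at most $1-\eta/\log B$. We use this in two ways.

(a) Mark at most $k$ children of each interval, and let $\epsilon'>k/B$. The points that enter marked children with upper frequency at least $\epsilon'$ form a set of dimension less than one. Take weights proportional to $e^t$ on the marked children and to $1$ on the others, with $t>0$ small.

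(b) Delete one child of some of the intervals. The points that never enter a deleted child, but enter a sibling of one with upper frequency at least $\epsilon'>0$, form a set of dimension less than one. Take the weight $0$ on a deleted child, $B/(B-1)$ on its siblings, and $1$ elsewhere.

A set of integers of upper density at least $\epsilon$ has relative upper density at least $\epsilon$ in some residue class. So (2) follows from (a) with $B=M$ and $k=3$.

For (1), take $B>(8P+12)/\epsilon$. Whenever an interval has a child contained in $\bigcup\cG$, delete one such child. If $l$ is porous for $x$, then the dyadic interval of length $2^{-l-1}$ containing $x$ either has a deleted sibling, or is among the first or last $2P+3$ children of its parent. Apply (a) and (b) with $\epsilon'=\epsilon/2$.
\end{proof}

\section{Tongues and bad scales}\label{tongue_sec}

In this section we show that, outside a set of parameters of dimension less than one, most scales are good in the following sense.

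\begin{defn}\label{bad_def}
Let $K\ge4$. An integer $k\ge0$, or the scale $m=2^{-k}$, is \emph{$K$-bad} for $a$ if there is a chain $(J_j)_{j=0}^n$ with
\[
J_n\cap\cC_a\ne\emptyset,\qquad|J_n|=m,\qquad|J_j|\ge m/K\quad(0\le j\le n),
\]
such that the chain ending in $K\cdot J_n$ meets the same critical class at two different times. Otherwise it is \emph{$K$-good}.
\end{defn}

\begin{theorem}\label{rare_thm}
For every $K\ge4$ there is a set $E_K$ with $\dim_HE_K<1$ such that every $a\notin E_K$ is admissible, and its $K$-bad integers have upper density less than $1/2$.
\end{theorem}

\subsection{Moving the parameter along a chain}
The \emph{parameter size} of a chain is
\[
r(U)=\Big(\sum_{j=1}^n|U_j|^{-1}\Big)^{-1}.
\]
For a controlled chain, Lemma~\ref{chain_lem}(4) gives $n\lesssim(\min_{j\ge1}|U_j|)^{-2}$, and hence
\begin{equation}\label{cube_eqn}
r(U)\gtrsim\min_{j\ge1}|U_j|^3 .
\end{equation}

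\begin{lem}\label{move_lem}
Let $(U_j)_{j=0}^n$ be $(b,\tau)$-controlled, and let $y<z$ be the endpoints of $U_0$.
\begin{enumerate}[\upshape(1),leftmargin=8mm]
\item If $t\ge Cr(U)$, then $f_{a+t}^n(y)>f^n(z)$ and $f_{a-t}^n(z)<f^n(y)$.
\item Let $|t|\le Ar(U)$, and let $x_k\in U_k$, $i\le k\le j$, be an orbit of $f_{a+t}$. Then, with constants depending also on $A$,
\[
(f_{a+t}^{j-i})'(x_i)\lesssim\frac{|U_j|}{|U_i|},\qquad\partial_tf_{a+t}^{j-i}(x_i)\lesssim\frac{|U_j|}{r(U)}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $t>0$ and $y_k=f_{a+t}^k(y)$, and suppose that $y_n\le f^n(z)$. By monotonicity, $y_k\in U_k$ for all $k$. Choose a block whose positive indices $i,\dots,e$ carry at least the fraction $1/(b+1)$ of the sum defining $r(U)$. The points $f^{e-k}(y_k)$, $i-1\le k\le e$, lie in $U_e$. By the Koebe principle, their successive differences satisfy
\[
f^{e-k}(y_k)-f^{e-k}(y_k-t)\gtrsim t|U_e|/|U_k|.
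\]
Summing over $k$ gives $t\lesssim r(U)$. The second inequality is symmetric.

(2) If $i$ and $j$ lie in one block, then
\[
(f_{a+t}^{j-i})'(x_i)=(f^{j-i})'(x_i)\prod_{k=i+1}^j\frac{(f^{j-k})'(x_k)}{(f^{j-k})'(x_k-t)} .
\]
Both $x_k$ and $x_k-t=f(x_{k-1})$ lie in $U_k$. By the Koebe principle the $k$-th factor is at most $\exp(C|t|/|U_k|)$, so the product is bounded. Between blocks we use \eqref{nonflat_eqn}. This proves the first bound. The second follows from $\partial_tf_{a+t}^{j-i}(x_i)=\sum_{k=i+1}^j(f_{a+t}^{j-k})'(x_k)$.
\end{proof}

\subsection{From almost periodic chains to tongues}
Let $\theta\in\R$ have exact period $q$ under multiplication by $D$ modulo $1$. Whenever $\theta$ is given, we write
\[
p=(D^q-1)\theta,\qquad g=f^q-p,\qquad g_t=f_{a+t}^q-p .
\]
Note that $g^k=f^{kq}-(D^{kq}-1)\theta$.

\begin{defn}
For $c\in\Crit$, the \emph{tongue of $c$ of type $\theta$} is the interval
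\[
\cT=\cT(c,\theta)=\{a':\phi_{a'}(c)=\theta\}.
\]
Its \emph{scale} at the parameter $a$ is $m(\cT)=\min_{0\le j\le q}\big|f^j([g^{-1}(c),c])\big|$.
\end{defn}

We identify $(c,\theta)$ with $(c+1,\theta+1)$. By Lemma~\ref{basic_lem}, the tongues of a given $c$ are pairwise disjoint and have length less than $1$. Moreover $a+t\in\cT$ as soon as $g_t$ maps some compact interval containing $c$ into itself. If $a$ is admissible and $c\in\cC_a$, then $a$ lies in no tongue of $c$.

\begin{lem}\label{tongue_lem}
Suppose that $a\notin\cT=\cT(c,\theta)$. Let $(U_j)_{j=0}^s$, $s\ge q$, be a $(b,\tau)$-controlled chain with
\[
c\in U_0\cap g(U_0),\qquad|U_s|\le A|U_{s-q}|.
\]
Then, with constants depending on $b$, $\tau$ and $A$:
\begin{enumerate}[\upshape(1),leftmargin=8mm]
\item $|U_{j+q}|\asymp|U_j|$ for $0\le j\le s-q$, and $m(\cT)\asymp\min_{0\le j\le q}|U_j|$;
\item $\dist(a,\cT)\lesssim|\cT|$ and $|\cT|\gtrsim m(\cT)^3$;
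\item if $k\ge1$ and $I=[g^k(c),g^{k+1}(c)]\subset g(U_0)$, then
\[
\dist(a,\cT)\lesssim\big(|I|/|U_q|\big)^{1/C}|\cT| .
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $W=U_0^+\cap g(U_0^+)$. Then $f^j(W)$ is the intersection of $U_j^+$ with a translate of $U^+_{j+q}$. The point $f^j(c)$ is at a definite relative distance from the boundaries of both, so
\[
|f^j(W)|\asymp\min(|U_j|,|U_{j+q}|).
\]
For $j=s-q$ this is comparable to $|U_s|$. Lemma~\ref{chain_lem}(2), applied to $U_q^+,\dots,U_s^+$, gives $|f^j(W)|\gtrsim|U_{j+q}|$ for all $j$. Thus $|U_{j+q}|\lesssim|U_j|$.

Let $B_\eta$ be the closed $\eta|U_0|$-neighborhood of $c$. By Lemma~\ref{chain_lem}(3) we have $|g(B_\eta)|\lesssim\eta^{\ell_0}|U_0|$, so $|g(B_\eta)|\le\eta|U_0|/2$ for a small fixed $\eta$. As $a\notin\cT$, the interval $B_\eta$ is not mapped into itself. Hence $|g(c)-c|\gtrsim|U_0|$. Since $[c,g(c)]\subset g(U_0)$, we get $|U_q|\asymp|U_0|$, and so $|W|\asymp|U_0|$. Now Lemma~\ref{chain_lem}(2) gives $|f^j(W)|\gtrsim|U_j|$, that is, $|U_j|\lesssim|U_{j+q}|$. It also gives $|f^j([g^{-1}(c),c])|\asymp|U_j|$ for $0\le j\le q$.

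(2) Assume that $g(c)>c$; the other case is symmetric. Let $r$ be the parameter size of $U_0,\dots,U_q$. By Lemma~\ref{move_lem}(1), applied to $[g^{-1}(c),c]$, there is $t_*\in[-Cr,0)$ with $g_{t_*}(c)=c$. By monotonicity, $f_{a+t_*}^j(c)\in f^j([g^{-1}(c),c])\subset U_j$ for $0\le j\le q$.

Let $x\in B_\eta$ and $|t-t_*|\le\eta^{\ell_0}r$. We claim that for small $\eta$,
\[
|f_{a+t}^j(x)-f_{a+t_*}^j(c)|\lesssim\eta^{\ell_0}|U_j|\qquad(1\le j\le q).
\]
For $j=1$ this follows from Lemma~\ref{chain_lem}(3) and $r\le|U_1|$. For larger $j$, integrate the bounds of Lemma~\ref{move_lem}(2), with $i=1$, along the segment from $(f_{a+t_*}(c),t_*)$ to $(f_{a+t}(x),t)$. This is legitimate as long as the orbits stay in $(U_j^+)$, and for small $\eta$ the resulting estimate prevents them from leaving.

Since $|U_q|\lesssim|U_0|$ and $\ell_0>1$, we conclude that $g_t(B_\eta)\subset B_\eta$ for a small fixed $\eta$. Therefore $|\cT|\gtrsim r\gtrsim\dist(a,\cT)$. The second bound follows from (1) and \eqref{cube_eqn}.

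(3) Let $x=g^k(c)>c$. By Lemma~\ref{chain_lem}(2), the chain of length $q$ starting at $g^{-1}(I)$ has parameter size $r_1\lesssim(|I|/|U_q|)^{1/C}r$. By Lemma~\ref{move_lem}(1), $g_{t_1}(x)<x$ for $t_1=-Cr_1$. If $t_1\ge t_*$, then also $g_{t_1}(c)\ge c$, so $g_{t_1}$ maps $[c,x]$ into itself and $a+t_1\in\cT$. If $t_1<t_*$, we use $a+t_*\in\cT$. In both cases $\dist(a,\cT)\le Cr_1$.
\end{proof}

Near a periodic orbit, control comes for free. The proof is the shortest interval argument, familiar from \cite{MMS,SV}.

\begin{lem}\label{periodic_lem}
There are $b_0$ and $\tau_0$, depending only on $F$, with the following property. If $\theta$ has exact period $q$, $0\le s\le2q$, and $|\phi-\theta|\le D^{-s-2q}$ on $U_0$, then the chain $(U_j)_{j=0}^s$ is $(b_0,\tau_0)$-controlled.
\end{lem}
\begin{proof}
Let $z$ be a fixed point of $g$, and let $O=\bigcup_{j\ge0}(f^j(z)+\Z)$. Then $f(O)\subset O$, and the values of $\phi$ at distinct points of $O$ differ by more than $D^{-q}$. Let $G$ be a shortest interval between consecutive points of $O$. After a translation, its left endpoint is $f^{s'}(z)$ with $s\le s'<s+q$.

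Let $(T_j)_{j=0}^{s'}$ be the chain ending in $3\cdot G$. The interior of $T_{s'}$ contains only two points of $O$. So the interior of $T_j$ contains $f^j(z)$ and at most one other point of $O$. If it contains a critical point $c$, then $f^j(z)$ is $c$ itself or one of the two nearest points of $O$ on either side of $c$. This leaves at most $5\nu$ residues for $j$ modulo $q$, so the order of the chain is at most $15\nu$.

By Lemma~\ref{chain_lem}(1), the interval $G^+=f^{s-s'}(G)$ is $C^{-1}$-well inside $T_s$. Its left endpoint is $f^s(z)$, and $|\phi(G^+)|>D^{-2q}$. Using the right endpoint of $G$ instead, we get a second chain and an interval $G^-$ with right endpoint $f^s(z)$. Now $U_s\subset G^-\cup G^+$, and the union of the two chains provides the control.
\end{proof}

\subsection{Charging bad scales to tongues}

\begin{prop}\label{bad_prop}
For every $K\ge4$ there is $C=C(F,K)$ with the following property. Let $a$ be admissible, and let $m$ be a $K$-bad scale that is sufficiently small, depending on $a$ and $K$. Then there is a tongue $\cT$ of a critical point $c\in\cC_a$ such that
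\begin{equation}\label{charge_eqn}
m\le Cm(\cT),\qquad|\cT|\ge\frac{m(\cT)^3}{C},\qquad\dist(a,\cT)\le C\Big(\frac m{m(\cT)}\Big)^{1/C}|\cT|.
\end{equation}
\end{prop}
\begin{proof}
Let $(J_j)_{j=0}^n$ be as in Definition~\ref{bad_def}. Let $(T_j)$ and $(S_j)$ be the chains ending in $K\cdot J_n$ and $2K\cdot J_n$. Discarding an initial segment, we may assume that $T_0$ meets a critical class that is met again later, and that $T_1,\dots,T_n$ meet no class twice. Then $(T_j)$ has order at most $\nu+1$, so $(J_j)$ is controlled.

Let $x_j\in J_j$ be the orbit ending at the midpoint of $J_n$. By Lemma~\ref{chain_lem}(2), and by uniform continuity of $\phi$ for small $m$,
\begin{equation}\label{setup_eqn}
J_j\supset[x_j-m/C,\,x_j+m/C],\qquad|\phi(S_j)|\le\tfrac16D^{j-n}.
\end{equation}
In Steps 1 and 2 we either prove \eqref{charge_eqn} or arrive at the following configuration, in which the orbit follows a cycle for several periods.
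\begin{itemize}[leftmargin=10mm]
\item[$(*)$] There are $c\in\Crit$, a type $\theta$ of exact period $q$, an integer $k\ge1$, times $0\le j_0<n'\le n$ with $\sigma=n'-j_0\ge q\max(k,2)$, and a translate $x$ of $x_{j_0}$, such that $Y=\hull\{x,g^{-k}(c),g^{2-k}(c)\}$ satisfies
\[
|f^\sigma(Y)|+|J_{n'}|\lesssim m,\qquad|\phi-\theta|\le D^{-\sigma-2q}\ \text{ on }Y.
\]
\end{itemize}

\noindent\underline{Step 1: $(S_j)$ has order greater than a large constant $N=N(F,K)$.}
There are $c\in\Crit$ and a set $\Gamma$ of at least $N/2\nu$ times $j$ with the following property. A translate $\widetilde S_j$ of $S_j$ contains $c$, and the corresponding translates $\widetilde x_j$ of $x_j$ all lie on the same side of $c$. We claim that there are $j_0<j_1<\dots<j_5$ in $\Gamma$ with $\widetilde x_{j_i}\in\widetilde S_{j_0}$ for all $i$.

If not, a greedy choice gives $i_1<\dots<i_L$ in $\Gamma$, with $L\ge N/10\nu$, such that $\widetilde x_{i_v}\notin\widetilde S_{i_u}$ whenever $u<v$. These points move away from $c$, so they all lie in $[c,\widetilde x_{i_L}]\subset\widetilde S_{i_L}$. Hence the points $y_u=f^{n-i_L}(\widetilde x_{i_u})$ lie in an interval of length $2Km$. For $u<v$, the point $y_v$ is outside $f^{n-i_L}(\widetilde S_{i_u})$, which contains the $m/C$-neighborhood of $y_u$ by \eqref{setup_eqn}. Thus $L\le2KC+1$, which is false for large $N$. The claim follows.

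Put $n'=n$ and $\sigma=n-j_0$. Let $q_*=j_{i+1}-j_i$ be the least of the five gaps, and write $f^{q_*}(\widetilde x_{j_i})=\widetilde x_{j_{i+1}}+p_*$ with $p_*\in\Z$. Let $\theta=p_*/(D^{q_*}-1)$, and let $q\le q_*$ be its exact period. We have
\[
(D^{q_*}-1)\big(\phi(\widetilde x_{j_i})-\theta\big)=\phi(\widetilde x_{j_{i+1}})-\phi(\widetilde x_{j_i}),
\]
so \eqref{setup_eqn} gives $|\phi-\theta|\le\frac13D^{-\sigma}$ on $\widetilde S_{j_0}$.

Next write $f^{j_4-j_0}(\widetilde x_{j_0})=\widetilde x_{j_4}+p'$ with $p'\in\Z$. Since $n-j_4\ge q$,
\[
\big|(D^{j_4-j_0}-1)\theta-p'\big|\le\tfrac23D^{j_4-n}<\frac1{D^q-1}.
\]
The left side is a multiple of $1/(D^q-1)$, so it vanishes. Thus $j_4-j_0=kq$ with $k\ge4$, and
\[
g^k(\widetilde x_{j_0})=\widetilde x_{j_4}\in\widetilde S_{j_0},\qquad g^k(\widetilde S_{j_0})=\widetilde S_{j_4}\ni c.
\]
Take $x=\widetilde x_{j_0}$. The $g$-orbit of $c$ is monotone, so $Y\subset\widetilde S_{j_0}$ and $|f^\sigma(Y)|\le2Km$. Each of the three points spanning $Y$ is mapped into $\widetilde S_{j_0}$ by $g^k$ or $g^{k-2}$. By \eqref{linear_eqn}, this gives $(*)$.
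\smallskip

\noindent\underline{Step 2: $(S_j)$ has order at most $N$.}
Now $(T_j)$ is controlled. There are $c\in T_0\cap\Crit$, $1\le q_*\le n$ and $p_*\in\Z$ with $c+p_*\in T_{q_*}$. Let $\theta=p_*/(D^{q_*}-1)$, of exact period $q$, and $\cT=\cT(c,\theta)$. The interval $T_0$ contains $c$ and $g^{-q_*/q}(c)$, hence also $g^{-1}(c)$. Since $f^n(c)\in T_n$, we have $c\in\cC_a$ by \eqref{near_eqn}, and so $a\notin\cT$. Finally, $|T_n|\le K^2|T_{n-q}|$. Hence Lemma~\ref{tongue_lem} applies to $(T_j)$, and $|T_{j+q}|\asymp|T_j|$.

If $n<5q$, then $m(\cT)\asymp\min_{j\le n}|T_j|\asymp m$, and \eqref{charge_eqn} follows from Lemma~\ref{tongue_lem}(2).

If $n\ge5q$, take $j_0=0$, $n'=\sigma=n-3q$, $k=1$ and $x=x_0$. Then $Y\subset T_0\cup g(T_0)$, and $|T_{n'}|+|T_{n'+q}|\lesssim m$. Since $c,g^{-1}(c)\in T_0$, it follows from \eqref{linear_eqn} and \eqref{setup_eqn} that $|\phi(c)-\theta|\le\frac13D^{-n}$. So $|\phi-\theta|\le D^{q-n}=D^{-\sigma-2q}$ on $T_0\cup g(T_0)$, and $(*)$ holds.
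\smallskip

\noindent\underline{Step 3: $(*)$ implies \eqref{charge_eqn}.}
Write $\sigma=k_1q+i$ with $0\le i<q$. Put $h=k_1-k+1\ge1$ and $s=q+i\le\sigma$. The interval $g^{k_1}(Y)$ contains $g^{h-1}(c)$ and $I=[g^h(c),g^{h+1}(c)]$. Its image under $f^i$ is a translate of $f^\sigma(Y)$ and contains a translate of $x_{n'}$. In particular $|f^i(I)|\lesssim m$, and a forward iterate of $c$ lies within $Cm$ of $\cC_a$. So $c\in\cC_a$ and $a\notin\cT=\cT(c,\theta)$.

Consider the chain $(U_j)_{j=0}^s$ defined by
\[
g(U_0)=\hull\big(\{c\}\cup g^{k_1}(Y)\big).
\]
By \eqref{linear_eqn} we have $|\phi-\theta|\le D^{-s-2q}$ on $U_0$. So this chain is controlled, by Lemma~\ref{periodic_lem}. It satisfies
\begin{equation}\label{U_eqn}
U_0\supset[c,g^h(c)],\qquad g(U_0)\supset\{c\}\cup I,\qquad|U_s|\lesssim\big|f^i([c,g^h(c)])\big|+m .
\end{equation}
Also $U_0$ contains $g^{k_1-1}(x)$, which is a translate of $x_{n'-s}$. Let $(J'_j)_{j=0}^s$ be the chain starting at the corresponding translate of $J_{n'-s}$.

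We now enlarge $(U_j)$. If $U_s\subset J'_s$, replace it by $(J_j')$. Otherwise $|U_s|\gtrsim m$ by \eqref{setup_eqn}, and we replace it by $(U_j^+)$. In both cases the new chain is controlled and satisfies \eqref{U_eqn}, and $|U_s\cap J_s'|\gtrsim m\gtrsim|J'_s|$. By Lemma~\ref{chain_lem}(2), applied inside $(J_j')$, we get $|U_j|\gtrsim m$ for all $j$. Together with \eqref{U_eqn}, this shows that $|U_s|\lesssim|U_i|=|U_{s-q}|$.

So Lemma~\ref{tongue_lem} applies. Its first two parts give $m\lesssim m(\cT)\lesssim|U_s|$ and $|\cT|\gtrsim m(\cT)^3$. By Lemma~\ref{chain_lem}(2),
\[
\frac{|I|}{|U_q|}\lesssim\Big(\frac{|f^i(I)|}{|U_s|}\Big)^{1/C}\lesssim\Big(\frac m{m(\cT)}\Big)^{1/C}.
\]
The last inequality in \eqref{charge_eqn} now follows from Lemma~\ref{tongue_lem}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rare_thm}]
Let $a$ be admissible, and let $C$ be the constant of Proposition~\ref{bad_prop}. To each large bad integer $k$ assign a tongue $\cT$ as in \eqref{charge_eqn}, and the integer $l$ with
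\[
2^{-l}\le\Big(\frac{2^{-k}}{Cm(\cT)}\Big)^{1/C}|\cT|<2^{1-l}.
\]
Then $|\cT|\ge2^{-l}$ and $\dist(a,\cT)\le P2^{-l}$, for an integer $P=P(F,K)$. Thus $l$ is porous for $a$ with respect to the family $\cG_c$ of tongues of some $c\in\cC_a$. For large $k$, \eqref{charge_eqn} and $|\cT|<1$ give $0\le l\le5k$.

For a given $l$ there are at most $\nu(2P+3)$ possible tongues, by disjointness. For given $l$ and $\cT$ there are at most $C+1$ possible values of $k$. Hence there is $\epsilon=\epsilon(F,K)>0$ with the following property. If the bad integers have upper density at least $1/2$, then for some $c\in\cC_a$ the porous integers for $\cG_c$ have upper density at least $\epsilon$. Since $a\notin\bigcup\cG_c$, the theorem follows from Lemma~\ref{porosity_lem}(1) and Lemma~\ref{basic_lem}(3).
\end{proof}

\section{Expansion on the chaotic set}\label{expansion_sec}

In this section $C$ depends only on $F$. We write $C'$ for constants that may also depend on $a$ and on the number $M$ introduced below. A term $O(1)$ may depend in addition on the orbit under consideration, but not on time.

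\subsection{Intervals shrink at most polynomially}
By Remark~\ref{chain_rem}, we can fix a power of two $K_0\ge4$ such that $T_0\supset3\cdot J_0$ whenever $T_n=K_0\cdot J_n$, $|T_n|\le1$, and $(T_j)$ has order at most $\nu$.

\begin{lem}\label{shrink_lem}
There is $\beta=\beta(F)\ge1$ such that for $a\notin E_{K_0}$, every interval $J$ with $|J|\le1$ that meets $\cC_a$ satisfies $|f^n(J)|\ge|J|^\beta/C'$ for all $n\ge0$.
\end{lem}
\begin{proof}
Fix $n$, and put $\mu(I)=\min_{0\le j\le n}|f^j(I)|$. This is continuous and strictly increasing in $I$, and it equals $1$ when $|I|=1$. For each $k$ with $\mu(J)\le2^{-k}\le1/K_0$, let $J^k\supset J$ be the concentric interval with $\mu(J^k)=2^{-k}$.

Suppose that $k$ is $K_0$-good, and let $j\le n$ satisfy $|f^j(J^k)|=2^{-k}$. The chain of length $j$ ending in $K_0\cdot f^j(J^k)$ has order at most $\nu$. Hence $\mu(3\cdot J^k)\le K_02^{-k}$. It follows that $J^{k'}\supset3\cdot J^k$ for all $k'\le k-\log_2K_0$ in our range. So the range contains at most $C\log(1/|J|)+C$ good integers. By Theorem~\ref{rare_thm} it contains at least $\frac12\log_2(1/\mu(J))-C'$ of them.
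\end{proof}

\subsection{Tame orbits}
Let $R_*$ be a quarter of the least distance between two critical points. For a point $z\in\cC_a$ whose forward orbit $z_n=f^n(z)$ avoids $\Crit$, put
\begin{gather*}
\Lambda_n=(f^n)'(z),\qquad d_n=\dist(z_n,\Crit),\qquad
R_n=\min\Big(R_*,\ \dist\Big(z_n,\bigcup_{j=1}^nf^j(\Crit)\Big)\Big),\\
e_n=\log^+\frac{R_n}{d_n},\qquad s_n=\max_{0\le j\le n}\log\frac{\Lambda_j}{\min(d_j,R_j)} .
\end{gather*}
Here $R_0=R_*$. We write $\Lambda_n(z)$, $d_n(z)$, and so on, when the point has to be named. The number $e_n$ is the part of the depth of the $n$-th iterate that is not forced by earlier passages near $\Crit$. It plays the role of the depth of an essential return in \cite{BC,Ts,GaS}.

\begin{lem}\label{tame_lem}
There is $C_1=C_1(F)$ with the following property. Let $M\ge8$ be a power of $2$, and call $z$ \emph{tame} if
\begin{equation}\label{tame_eqn}
\sum_{j\le n}\big(e_j-\log(C_1M)\big)^+\le\frac{C_1}{M}s_n+O(1).
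\end{equation}
\begin{enumerate}[\upshape(1),leftmargin=8mm]
\item There is a set $E'_M$ with $\dim_HE'_M<1$ such that for $a\notin E_{K_0}\cup E_M'$, every critical value of $f$ that lies in $\cC_a$ is tame.
\item For every $a$, the points of $\cC_a$ that are not tame form a set of Hausdorff dimension less than one.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Fix $c\in\Crit$. For a dyadic interval $\omega$, let $j\ge0$ be least such that $f_{a'}^{j+1}(c)\in\Crit$ for some $a'\in3\cdot\omega$. If such a $j$ exists and $a'$ is unique, put $\xi(\omega)=a'$. Let $E_M'$ be the union, over the critical classes, of the sets given by Lemma~\ref{porosity_lem}(2).

Let $z=f(c)\in\cC_a$, and let $j\le n$ satisfy $e_j\ge\log2$. Let $(J_i)_{i=-1}^j$ be the chain ending in the $R_j/2$-neighborhood of $z_j$, so that $c\in J_{-1}$. It is $(1,\frac12)$-controlled. Let $r$ be its parameter size. The intervals $J_0,\dots,J_{j-1}$ avoid $\Crit$, and $J_j$ contains exactly one critical point $c'$.

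By the Koebe principle and Lemma~\ref{move_lem}(2), we have $f_{a+t}^{i+1}(c)\in J_i$ for all $i\le j$ when $|t|\le r/C$. The chain ending in $[z_j,c']$ has parameter size $\lesssim e^{-e_j}r$. So by Lemma~\ref{move_lem}(1), the unique solution of $f_{a+t}^{j+1}(c)=c'$ satisfies $|t|\le Ce^{-e_j}r$. Consequently, every $l$ with
\[
CMe^{-e_j}r\le2^{-l}\le r/2C
\]
is central for $a$, and the least time in the definition of $\xi$ is $j$. In particular, different $j$ give disjoint sets of integers $l$. For $C_1$ large, the time $j$ contributes at least $e_j-\log(C_1M)$ of them.

It remains to bound $l$. We have $1\ge|J_0|\asymp R_j/\Lambda_j\ge e^{-s_n}$ and $d_j/\Lambda_j\ge e^{-s_n}$, so $e_j\le s_n+C$. By \eqref{cube_eqn} and Lemma~\ref{shrink_lem}, $r\ge e^{-3\beta s_n}/C'$. Thus $l\le Cs_n+C'$. The central integers have upper density less than $4/M$, and \eqref{tame_eqn} follows.

(2) Argue in the same way in the dynamical line. Now $\xi(\omega)$ is the point of $3\cdot\omega$ that hits $\Crit$ first, if there is exactly one. The Koebe principle replaces Lemma~\ref{move_lem}, with $r=R_j/\Lambda_j$. The points whose orbits meet $\Crit$ form a countable set.
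\end{proof}

The next proposition shows that an orbit can only descend through a good scale by adding to the sum in \eqref{tame_eqn}.

\begin{prop}\label{recurrence_prop}
For every $M$ there is $K=K(F,M)$ such that, for $a\notin E_K$ and every tame $z$,
\[
\log\frac1{d_n}\le\frac{C\log M}{M}\,s_n+O(1).
\]
\end{prop}
\begin{proof}
Let $B=(CM)^C$ with $C$ large, $A=B^{\nu+1}$, and let $K$ be a large multiple of $A$. Fix $n$. For $j\le n$ and an interval $U\ni z_j$, put
\[
\lev_j(U)=\min_{0\le i\le n-j}|f^i(U)|,\qquad\mu_j=\min_{c\in\Crit}\lev_j([z_j,c]).
\]
Note that $\mu_n=d_n$. Let $m=2^{-k}$ be a $K$-good scale with $d_n\le m\le1/K$, and let $j$ be the first time with $\mu_j\le m$. Enlarge the interval $[z_j,c]$ realizing $\mu_j$ to an interval $J_j$ with $\lev_j(J_j)=m$. Let $(J_i)_{i=0}^{j_*}$ be the chain through $J_j$, stopped at a time $j_*\in[j,n]$ with $|J_{j_*}|=m$. For $\alpha\le K$, let $(J_i^\alpha)$ be the chain ending in $\alpha\cdot J_{j_*}$.

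We claim that $(J_i^A)$ meets $\Crit$ at no more than $\nu+1$ times. This is clear if $(J_i^K)$ meets no class twice. Otherwise let $i_0$ be largest such that it meets a class twice during $[i_0,j_*]$. During these times it meets $\Crit$ at most $\nu+1$ times, so this segment of $(J_i^A)$ is $(\nu+1,1)$-controlled. Since $m$ is good, there is $i_1\ge i_0$ with $|J_{i_1}|<m/K$, and necessarily $i_1<j$. By Lemma~\ref{chain_lem}(2),
\[
|J^A_{i_1}|\le CA|J_{i_1}|<m .
\]
If $J_i^A$ met $\Crit$ for some $i\le i_1$, we would get $\mu_i<m$, contrary to the choice of $j$. This proves the claim.

For $0\le h\le\nu+1$, consider the first time at which $(J_i^{B^h})$ meets $\Crit$. It is at most $j$, and it is non-increasing in $h$. By the claim, it takes the same value $t$ for some $h$ and $h+1$. Put $U=J_t^{B^h}$, $\widehat U=J_t^{B^{h+1}}$ and $\rho=|U|$.

The interval $U$ contains $z_t$ and a critical point. The interval $\widehat U$ contains no critical value of $f^t$, has length at most $1$, and contains $(B^{1/C}/C)\cdot U$ by Remark~\ref{chain_rem}. By the choice of $B$, it follows that $\widehat U$ contains the $2\rho$-neighborhood of $z_t$, and that
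\begin{equation}\label{rho_eqn}
d_t\le\rho\le\frac{R_t}{3C_1M}.
\end{equation}
We have $\lev_t(U)\ge m$, because $\mu_t>m$ if $t<j$, and $U\supset J_j$ if $t=j$. Also $\lev_t(\widehat U)\le Am$. Thus
\[
m\le\lev_t([z_t-\rho,z_t+\rho])\le\lev_t([z_t-2\rho,z_t+2\rho])\le Am .
\]
So if two good scales lead to the same $t$ and have ratio greater than $A$, then their radii $\rho$ have ratio greater than $2$. By \eqref{rho_eqn}, at most $C\log A\cdot(e_t-\log(C_1M))^+$ good scales lead to a given $t$. There are at least $\frac12\log_2(1/d_n)-C'$ good scales in our range. Summing over $t\le n$ and using \eqref{tame_eqn} completes the proof.
\end{proof}

We now fix the constants. Let $a\notin E_{K_0}\cup E_K$ and let $z$ be tame. If $R_n<R_*$, then $R_n=|f^{n-j}([z_j,c])|$ for some $j<n$ and $c\in\Crit$, so $R_n\ge d_j^\beta/C'$ by Lemma~\ref{shrink_lem}. Hence
\[
\log\frac1{\min(d_n,R_n)}\le\kappa s_n+O(1),\qquad\kappa=\frac{C\log M}M .
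\]
Put $\epsilon_0=1/(24\ell)$. Fix $M$ so large that $\kappa\le1/(8\ell)$ and $C_1/M\le\epsilon_0/4$. Let $K=K(F,M)$, and define
\[
E=E_{K_0}\cup E_K\cup E'_M .
\]
Then $\dim_HE<1$. \emph{From now on $a\notin E$.}

For $j<n$, the pullback to time $j$ of the $R_n/2$-neighborhood of $z_n$ contains no critical point and no critical value of $f^j$. By the Koebe principle, $\min(d_j,R_j)/\Lambda_j\gtrsim R_n/\Lambda_n$. Hence $s_n\le\log\Lambda_n+\kappa s_n+O(1)$. We conclude that every tame point satisfies
\begin{equation}\label{slow_eqn}
\log\Lambda_n\le s_n\le2\log\Lambda_n+O(1),\qquad
\log\frac1{\min(d_n,R_n)}\le\frac{\log\Lambda_n}{4\ell}+O(1).
\end{equation}
For the critical values in $\cC_a$, the terms $O(1)$ are bounded by some $C'$.

\subsection{Exponential growth of derivatives}
To bound the total depth of all returns we use a binding argument in the spirit of \cite{BC,GaS}. The points in the next two lemmas need not be tame, but their orbits are assumed to avoid $\Crit$.

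\begin{lem}\label{binding_lem}
Let $z\in\cC_a$ and $R_t=R_t(z)<\min(R_*,m_0(a))$. Write $R_t=|z_t-f^{t-j}(c)|$ with $0\le j<t$ and $c\in\Crit$. Put $v=f(c)$, $i=t-j-1$ and $\Delta=|z_j-c|$. Then $v\in\cC_a$, and
\[
d_t+R_t\ge d_i(v)\ge\frac{\Delta^{1/4}}{C'},\qquad s_i(v)\le2\ell\log\frac1\Delta+C',\qquad\frac{\Lambda_t}{\Lambda_j}\le C'\Delta^{-2\ell}.
\]
\end{lem}
\begin{proof}
We have $v\in\cC_a$ by \eqref{near_eqn}, so $v$ is tame. Let $H=(f^i)'\circ f^{-i}$. By \eqref{concave_eqn}, $\sqrt H$ is concave on $[z_t-R_t,z_t+R_t]$. One endpoint of this interval is $v_i$, so $H\ge H(v_i)/4=\Lambda_i(v)/4$ on $[v_i,z_t]$. Therefore
\[
\Delta^\ell\lesssim|z_{j+1}-v|\le4R_t/\Lambda_i(v),
\]
and $\Lambda_i(v)\lesssim\Delta^{-\ell}$. By \eqref{slow_eqn} for $v$, this gives the first two assertions, and also $R_i(v)\ge\Delta^{1/4}/C'$.

The function $\sqrt H$ stays concave for a distance $R_i(v)$ beyond $v_i$. Hence $H(z_t)\le\Lambda_i(v)/R_i(v)^2$. Since $\Lambda_t/\Lambda_j=F'(z_j)H(z_t)$, the last assertion follows.
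\end{proof}

Let $\delta>0$ be small, depending on $a$. The constants $C'$ do not depend on $\delta$. A time $t\ge0$ is a \emph{return} if $d_t<\delta$. Put
\[
h_t=\log^+(\delta/d_t),\qquad Z_n=\sum_{t\le n}h_t,\qquad N_n=\#\{t\le n:d_t<\delta\}.
\]

\begin{lem}\label{return_lem}
If $t<t'$ are consecutive returns of $z\in\cC_a$, then $\Lambda_{t'}/\Lambda_t\ge\delta^{-1/3}e^{-\ell h_t}$.
\end{lem}
\begin{proof}
Let $y=z_{t+1}$ and $k=t'-t-1$. The points $y_0,\dots,y_{k-1}$ are at distance at least $\delta$ from $\Crit$. If $R_k(y)<\delta^{1/2}$, then Lemma~\ref{binding_lem} would give $2\delta^{1/2}\ge\delta^{1/4}/C'$. Hence $R_k(y)\ge\delta^{1/2}$.

Let $c$ be the critical point nearest to $z_t$, and $v=f(c)$. By \eqref{near_eqn}, $v\in\cC_a$. If $|v_k-y_k|\le\delta^{1/2}/2$, then $d_k(v)\le\delta^{1/2}$. The Koebe principle and \eqref{slow_eqn} then give $\Lambda_k(y)\asymp\Lambda_k(v)\ge\delta^{-2\ell}/C'$. Otherwise, the Koebe principle gives $\Lambda_k(y)\gtrsim\delta^{1/2}/|y-v|$. In both cases $\Lambda_k(y)\ge\delta^{1/2-\ell_c}/C'$. Multiply by $F'(z_t)\asymp(\delta e^{-h_t})^{\ell_c-1}$.
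\end{proof}

\begin{theorem}\label{growth_thm}
Let $a\notin E$, and let $\delta$ be sufficiently small. Then every tame point $z\in\cC_a$ satisfies
\[
Z_n\le\epsilon_0s_n+O(1)\qquad\text{and}\qquad\liminf_{n\to\infty}\frac1n\log\Lambda_n>0 .
\]
In particular, every critical point in $\cC_a$ satisfies the Collet--Eckmann condition.
\end{theorem}
\begin{proof}
Multiplying the estimates of Lemma~\ref{return_lem}, we get
\begin{equation}\label{count_eqn}
N_n\log(1/\delta)\le3s_n+3\ell Z_n+O(1).
\end{equation}
If $z$ is a critical value, the term $O(1)$ can be dropped, because $\Lambda_t\ge\delta^{-1/3}$ at the first return by \eqref{slow_eqn}.

We first prove, by induction on $n$, that $Z_n(z)\le\epsilon_0s_n(z)$ for all critical values $z\in\cC_a$. We may assume that $N_n\ge1$. Let $t\le n$ be a return. If $R_t\ge\delta$, then $h_t\le e_t$. If $R_t<\delta$, take $j=j(t)$, $c$, $v$, $i$ and $\Delta$ from Lemma~\ref{binding_lem}. Since $d_i(v)\le2\max(d_t,R_t)$,
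\[
h_t\le e_t+h_i(v)+\log2 .
\]
The lemma gives $\Delta^{1/4}\le2C'\delta$, so $\Delta\le\delta^2$. Therefore $c$ is the critical point nearest to $z_j$, and $\log(1/\Delta)\le2h_j$. It follows that $s_i(v)\le6\ell h_j$.

Distinct returns $t$ with the same $j$ have the same $v$ and distinct indices $i<n$. By the induction hypothesis for $v$, their terms $h_i(v)$ add up to at most $6\ell\epsilon_0h_j=h_j/4$. We sum over all returns, and use \eqref{tame_eqn} and $N_n\ge1$:
\[
Z_n\le\frac{C_1}Ms_n+C'N_n+\frac14Z_n .
\]
For small $\delta$, \eqref{count_eqn} gives $C'N_n\le\frac14\epsilon_0s_n+\frac14Z_n$. As $C_1/M\le\epsilon_0/4$, we obtain $Z_n\le\epsilon_0s_n$. This completes the induction.

For an arbitrary tame point, the same computation uses the bound just proved for the critical values. It gives $Z_n\le\epsilon_0s_n+O(1)$.

Now fix $\delta$. Apply Lemma~\ref{basic_lem}(4) between the returns, and $F'(z_t)\gtrsim\delta^\ell e^{-\ell h_t}$ at the returns. For some $L=L(a,\delta)$ this yields
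\[
n\log\lambda\le\log\Lambda_n+L(N_n+1)+\ell Z_n .
\]
By \eqref{count_eqn}, \eqref{slow_eqn} and the bound on $Z_n$, the right side is at most a constant multiple of $\log\Lambda_n$, plus $O(1)$. Hence $\Lambda_n$ grows exponentially. The critical values in $\cC_a$ are tame by Lemma~\ref{tame_lem}(1).
\end{proof}

Every $a\notin E$ is admissible, so this proves Theorem~\ref{main_intro} and Corollary~\ref{dsm_cor}.

\subsection{Hausdorff dimension of the chaotic set}\label{size_subsec}
We keep $a\notin E$ and $\delta$ fixed.

\begin{lem}\label{large_lem}
There are $\bar R,\epsilon>0$, depending on $a$, such that for every tame $z$ the set $\{\lfloor\log_2\Lambda_t\rfloor:R_t\ge\bar R\}$ has upper density at least $\epsilon$ in the positive integers.
\end{lem}
\begin{proof}
By Lemma~\ref{shrink_lem}, we can choose $\bar R$ so small that $R_t<\bar R$ forces $\Delta\le\delta^2$ in Lemma~\ref{binding_lem}. In that case $\log\Lambda_t\le\log\Lambda_j+6\ell h_j$ for $j=j(t)$. In all cases $\log\Lambda_t\le\log\Lambda_{t-1}+L$, where $L=\log\max F'$.

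Descend from time $n$ to time $0$, passing from $t$ to $j(t)$ if $R_t<\bar R$, and to $t-1$ otherwise. This covers $[0,\log\Lambda_n]$ by intervals of two kinds. Those of the first kind have total length at most $6\ell Z_n\le\frac12\log\Lambda_n+O(1)$, by Theorem~\ref{growth_thm} and \eqref{slow_eqn}. Those of the second kind are the intervals $[\log\Lambda_t-L,\log\Lambda_t]$ with $R_t\ge\bar R$. Since $\Lambda_n\to\infty$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chaotic_intro}]
We first show that $\phi$ is not constant on any non-degenerate interval $I\subset\cC_a$. Suppose that it is. By Lemma~\ref{shrink_lem}, two iterates $f^n(I)$ and $f^{n+q}(I)$ intersect modulo $1$. So $\phi\equiv p/(D^q-1)$ on $f^n(I)$ for some $p\in\Z$. By Lemma~\ref{basic_lem}(2), each point of $f^n(I)$ converges to a fixed point of $f^q-p$. That fixed point lies in $\cC_a$, so it is repelling. Hence $f^n(I)$ consists of repelling fixed points, which is absurd.

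If $f$ has no attracting cycle, then $\cC_a=\R$ and $\phi$ is a conjugacy. By Theorem~\ref{growth_thm} we are in case (1).

Suppose that $f$ has an attracting cycle. Then $\cC_a$ contains no interval, since the iterates of such an interval would cover the circle. By compactness, there is a family of compact intervals outside $\cC_a$, finite modulo $1$, such that every interval of length $\bar R/2$ contains one of them.

Let $z$ be tame and $R_t\ge\bar R$. By the Koebe principle, $\cC_a$ has a gap of length at least $1/(C'\Lambda_t)$ within distance $C'/\Lambda_t$ of $z$. Apply Lemma~\ref{porosity_lem}(1) to the family of gaps of $\cC_a$. By Lemma~\ref{large_lem}, the tame points form a set of dimension less than one. Together with Lemma~\ref{tame_lem}(2), this gives $\dim_H\cC_a<1$.

Finally, suppose in addition that some critical point $c$ lies in $\cC_a$, and let $z=f(c)$. Take a large $n$ with $R_n\ge\bar R$. Let $r$ be the parameter size of the chain of length $n+1$ that ends in $[z_n,z_n+\bar R/2]$. Then $r\lesssim1/\Lambda_n$, which tends to $0$. By Lemma~\ref{move_lem}, the point $f_{a+t}^{n+1}(c)$ crosses this interval during $0\le t\le Cr$, at speed $\lesssim1/r$. So it spends a time at least $r/C'$ in one of the compact intervals chosen above. These intervals remain in attracting basins for all parameters near $a$.

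Thus $a$ is not a Lebesgue density point of the closed set $\{a':c\in\cC_{a'}\}$, and such parameters $a$ form a null set. For the other parameters of the second kind, $\cC_a$ avoids $\Crit$ and is hyperbolic by Lemma~\ref{basic_lem}(4).
\end{proof}

\end{document}
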